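\documentclass{amsart}
\usepackage{amssymb,latexsym}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}\numberwithin{theorem}{section}

\begin{document}

\title[Stability of large data blowup for the $L^2$-critical NLS]
{On the stability of large data blowup for the $L^2$-critical focusing nonlinear Schr\"odinger equation in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a dichotomy for all finite time blowup solutions of the focusing mass-critical nonlinear Schr\"odinger equation with data in $H^1(\R^d)$, $d\ge7$, with no restriction on the mass and no symmetry. In the first case, the collapsing mass concentrates at the pseudoconformal scale $O(T-t)$ and the residual profile has finite energy. In the second, it is spread over a width of at least $(T-t)^{1/2}$, up to logarithms, and the blowup is stable. In particular, all blowup slower than the pseudoconformal rate is stable. This is a large data counterpart of the dichotomy proved by F.~Merle and P.~Rapha\"el near the ground state.
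\end{abstract}

\maketitle

\section{Introduction}

We study the Cauchy problem
\begin{equation}\label{nls}
\begin{cases}
iu_t+\Delta u=-|u|^{\frac4d}u\\
u(0)=u_0\in H^1(\R^d).
\end{cases}
\end{equation}
It has a unique maximal forward solution $u\in C([0,T);H^1)$, which conserves the \emph{mass} and the \emph{energy},
$$
M(u):=\int_{\R^d}|u|^2\,dx,\qquad E(u):=\int_{\R^d}\Bigl(\tfrac12|\nabla u|^2-\tfrac d{2(d+2)}|u|^{2+\frac4d}\Bigr)dx.
$$
If $T<\infty$, then $\|\nabla u(t)\|_2\to\infty$ as $t\nearrow T$, and we say that $u$ blows up at time $T$; see \cite{caz}. The scaling $u\mapsto\lambda^{d/2}u(\lambda^2t,\lambda x)$ preserves both the equation and the mass.

Let $Q$ be the ground state, that is, the positive radial $H^1$ solution of $\Delta Q-Q+Q^{1+4/d}=0$. Solutions with $M(u)<M(Q)$ are global, and nonzero solutions with $M(u)\le M(Q)$ have nonnegative energy, \cite{wein}. At mass $M(Q)$, the only blowup solution up to symmetries is the pseudoconformal transform of $e^{it}Q$, \cite{merle}; it has width $T-t$. Negative energy forces blowup. This is due to Glassey, \cite{glassey}, for finite variance, to Ogawa and Tsutsumi, \cite{ot}, for radial data, and to X.~Liu, \cite{liu}, for all $H^1$ data.

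For general solutions, most of what is known about the size of the singularity comes from mass concentration theorems, starting with \cite{mt} and \cite{bourgain}. For $H^s$ data with $s$ close to one, Colliander, Raynor, Sulem, and Wright, \cite{crsw}, and Visan and Zhang, \cite{vz}, found the mass of $Q$ in a window of size about $(T-t)^{s/2}$. As noted in \cite{vz}, the expected width is about $(T-t)^{1/2}$, and the theory suffers from a lack of information on the blowup rate. Kwak and Kwon, \cite{kk}, have now shown that for all $L^2$ data the mass of $Q$ concentrates, along a sequence of times, in a window of size $o((T-t)^{1/2})$. For radial data they obtained the sharp log--log improvement. These theorems bound the width from above. They do not say which widths can occur, or which singularities survive a perturbation of the data.

Near the ground state, these questions were answered by Merle and Rapha\"el, \cite{mr1,mr2,mr3}, and Rapha\"el, \cite{raphael}. If $M(u)$ is slightly larger than $M(Q)$, then a blowup solution satisfies either
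$$
\|\nabla u(t)\|_2\sim\Bigl(\frac{\log|\log(T-t)|}{T-t}\Bigr)^{\frac12}\qquad\text{or}\qquad\|\nabla u(t)\|_2\gtrsim\frac1{T-t}.
$$
The first regime is stable and contains all solutions of negative energy; for rough perturbations of it, see \cite{cr,mmsz}. In the second regime, the part of the solution that does not collapse has a limit in $H^1$. The second regime contains the solutions of Bourgain and Wang, \cite{bw}, which are unstable, \cite{mrs}. The proofs linearize around $Q$ and use a spectral property which, for $d\ge2$, has been checked numerically in low dimensions, \cite{yrz}. For large mass there is no known profile around which to linearize, and several bubbles may collapse at one point, \cite{mar}.

Our goal is to obtain such a dichotomy for arbitrary mass. To state it, we need the following recent theorem of L.~Zhang, which settled a conjecture from \cite{mr3}.

\begin{theorem}[{\cite[Theorem 1.2]{zhang}}]\label{Z}
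Let $u$ be a solution to \eqref{nls} that blows up at time $T<\infty$. Then there exist $u^*\in L^2$, a finite nonempty set $S=\{a_1,\dots,a_J\}$, and numbers $m_j\ge M(Q)$ such that, as $t\nearrow T$,
$$
|u(t)|^2dx\rightharpoonup|u^*|^2dx+\sum_jm_j\delta_{a_j}
$$
against bounded continuous functions, and $u(t)\to u^*$ in $L^2(\dist(x,S)>r)$ for every $r>0$.
\end{theorem}

We call $u^*$ the \emph{residual profile} and write $m:=\sum m_j$ and $|x|_S:=\dist(x,S)$. We measure the spread of the collapsing mass, relative to the parabolic scale, by
\begin{equation}\label{omega}
\omega(t):=\int_{|x|_S\le\sqrt{T-t}}\frac{|x|_S^2}{T-t}\,|u(t,x)|^2dx+\Bigl(m-\int_{|x|_S\le\sqrt{T-t}}|u(t,x)|^2dx\Bigr)_+.
\end{equation}
A bubble of width $\rho(t)\ll\sqrt{T-t}$ centered on $S$ contributes about $\rho(t)^2/(T-t)$. This is $T-t$ for the pseudoconformal solution and $1/\log|\log(T-t)|$ for the log--log law. We show that there is a gap between these two behaviors.

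\begin{theorem}\label{gap}
Let $d\ge7$ and $\theta>\max\{1,\frac2{d-6}\}$. Let $u$ be any solution to \eqref{nls} that blows up at time $T<\infty$. Then exactly one of the following holds:
\begin{align*}
\text{\rm(I)}&\quad\limsup_{t\nearrow T}\ \frac{\omega(t)}{T-t}<\infty&&\text{(conformal type);}\\
\text{\rm(II)}&\quad\liminf_{t\nearrow T}\ |\log(T-t)|^\theta\,\omega(t)>0&&\text{(parabolic type).}
\end{align*}
\end{theorem}

Our main result is that the second alternative is always stable. The perturbation needs to be small only in $L^2$, provided its energy is bounded above.

\begin{theorem}\label{stable}
Let $d\ge7$ and let $u$ blow up at time $T<\infty$ with parabolic type. For all $E_0\in\R$ and $\sigma>0$ there exists $\gamma>0$ with the following property. Every solution $v$ with
$$
v(0)\in H^1,\qquad\|v(0)-u_0\|_2<\gamma,\qquad E(v)\le E_0
$$
blows up at a finite time within $\sigma$ of $T$. In particular, all data in an $H^1$ neighborhood of $u_0$ blow up, and the blowup time is continuous at $u_0$.
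\end{theorem}

The first alternative has the features of the Bourgain--Wang solutions.

\begin{theorem}\label{conformal}
Let $d\ge7$ and let $u$ blow up at time $T<\infty$ with conformal type. Then
$$
u^*\in H^1(\R^d)\qquad\text{and}\qquad E(u^*)\le E(u_0).
$$
Moreover, for $t$ close to $T$, $K\ge1$, and $0<s\le1$,
\begin{equation}\label{conc}
\int_{|x|_S\le K(T-t)}|u(t)|^2dx\ge m-\frac C{K^2}-C(T-t),\qquad\|u(t)\|_{\dot H^s}\ge\frac{c_s}{(T-t)^s}.
\end{equation}
\end{theorem}

The three theorems have the following immediate consequence.

\begin{corollary}\label{cor1}
Let $d\ge7$ and let $u$ blow up at time $T<\infty$. If
$$
\liminf_{t\nearrow T}\,(T-t)\|\nabla u(t)\|_2=0\qquad\text{or}\qquad u^*\notin H^1,
$$
then the blowup is stable in the sense of Theorem~\ref{stable}. On the other hand, if $u_0$ is an $H^1$ limit of data with global forward solutions, then the blowup is of conformal type.
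\end{corollary}

After a singularity of conformal type, one may restart the flow in $H^1$ from $u^*$. This gives a large data version of the principle that negative energy leads to stable collapse.

\begin{corollary}\label{cor2}
Let $d\ge7$ and $E(u_0)<0$. Put $u^{(0)}:=u$. Whenever $u^{(j)}$ blows up with conformal type, let $u^{(j+1)}$ be the solution issued from its residual profile. Then $u^{(j)}$ blows up with parabolic type for some $j<M(u_0)/M(Q)-1$.
\end{corollary}

In particular, both types occur in every dimension $d\ge7$.

Let us also say what we do not prove. The data belong to $H^1$, so the rough solutions of \cite{vz} are not covered. The quantity $\omega$ sees the widest part of the collapsing cluster, which may contain much narrower bubbles; hence (II) is not an upper bound on $\|\nabla u(t)\|_2$. We do not show that $u^*\notin H^1$ in case (II), or that every solution of type (I) is unstable. We do not expect the power of the logarithm to be optimal.

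The proofs use no information about the shape of the bubbles. Let $V$ be the variance about $S$, cut off at a radius comparable to $\sqrt\lambda$, and put $b=V/\lambda$. When $b$ is small, all the bubbles lie within a distance $\rho\sim\sqrt{\lambda b}$ of $S$. We choose the cutoff so that it departs from $|x|^2$ like $|x|^{k+2}$. For $k<d-2$, Hardy's inequality shows that the resulting terms in the virial identity have a favorable sign. Flattening the weight on the ball of radius $\rho$ then gives, roughly,
$$
V''\lesssim1+\lambda^{-1}b^{\frac k2-1}.
$$
The error is superlinear in $b$ when $k>4$, which explains the condition $d\ge7$.

Now, a nonnegative concave function on $(t_0-h,t_0+h)$ can at most double between $t_0$ and $t_0-h$. Taking $h=\lambda=T-t_0$ shows that $b$ hardly grows as we move backward from the blowup time; this yields Theorem~\ref{gap}. If nearby solutions survive past $T$, we may take $h=7\lambda$ instead. Then $b$ decays geometrically as we move backward, which yields Theorem~\ref{stable}.

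Two ingredients come from earlier work. Superquadratic virial weights were combined with Hardy's inequality in high dimensions by Tao, \cite{tao}, in his study of attractors. The Strichartz argument that controls the nonlinearity at the edge of the flat region (Lemma~\ref{edge}) is due to Liu, \cite{liu}, and Zhang, \cite{zhang}.

Section~2 fixes notation and constructs the weight. In Section~3 we prove that the localized variance is almost concave, and in Section~4 we estimate its increment backward in time. Sections 5, 6, and 7 contain the proofs of Theorems \ref{gap}, \ref{stable}, and \ref{conformal}.

\section{Preliminaries}

Fix $d\ge7$ and $\theta$ as in Theorem~\ref{gap}, and set
$$
q:=2+\tfrac4d,\qquad k:=4+\tfrac2\theta.
$$
Thus $4<k<d-2$ and $\frac k2-1=1+\frac1\theta$. In Sections 2 and 3, the constants $c_0,c_1,c_2,C_0$ and those implicit in $\lesssim$ depend only on $d$ and $k$. We fix a smooth nonincreasing function $\beta$ with $\beta=1$ on $[0,\frac12]$ and $\beta=0$ on $[1,\infty)$. We also fix a nondecreasing $C^4$ function $\zeta$ with $\zeta(r)=(r-1)_+^5$ for $r\le\frac32$ and $\zeta(r)=1$ for $r\ge2$.

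We use the Strichartz estimate (see \cite{caz}): if $(i\partial_t+\Delta)f=F_1+F_2$ on an interval $I\ni t_0$, then
\begin{equation}\label{str}
\|f\|_{L^q_{t,x}}\lesssim\|f(t_0)\|_2+\|F_1\|_{L^{q'}_{t,x}}+\|F_2\|_{L^1_tL^2_x}.
\end{equation}
We also use the Gagliardo--Nirenberg inequality
\begin{equation}\label{gn}
\int_U|f|^q\lesssim\Bigl(\int_U|f|^2\Bigr)^{\frac2d}\int_U\bigl(|\nabla f|^2+r^{-2}|f|^2\bigr),
\end{equation}
where $U$ is a ball of radius $r$ or an annulus $\{r\le|x-a|\le2r\}$.

The next lemma combines $L^2$ stability with persistence of regularity.

\begin{lemma}[\cite{caz,tvz}]\label{cont}
Let $u$ be an $H^1$ solution on $[0,T']$, and let $v_n(0)\in H^1$ converge to $u(0)$ in $L^2$. Then for large $n$ the $H^1$ solutions $v_n$ exist on $[0,T']$, and $v_n\to u$ in $C([0,T'];L^2)$.
\end{lemma}

For a real weight $a$, write
$$
\cB_a(f):=\int_{\R^d}\Bigl(4\,\nabla^2a(\nabla f,\nabla\bar f)-\Delta^2a\,|f|^2\Bigr)dx.
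$$
Let $v$ be an $H^1$ solution and let $\Phi(t,x)$ be a sufficiently regular weight with compact support in $x$. The localized virial identity (see \cite{ot}) reads
\begin{equation}\label{virial}
\frac{d^2}{dt^2}\int\Phi|v|^2=\cB_\Phi(v)-\tfrac4{d+2}\int\Delta\Phi\,|v|^q+4\operatorname{Im}\int\bar v\,\nabla\Phi_t\cdot\nabla v+\int\Phi_{tt}|v|^2.
\end{equation}

\begin{lemma}[The weight]\label{weight}
There exist $R_0\ge2$ and a radial $\phi\in C^4(\R^d)$, supported in $|x|\le R_0$, such that $0\le\phi\le|x|^2$ everywhere and $\phi\ge\frac12|x|^2$ for $|x|\le1$. Moreover, $\psi:=|x|^2-\phi$ and $w_0:=\min\{|x|,1\}^k$ satisfy
\begin{gather}
\nabla^2\psi\ge c_0w_0\,\mathrm{Id},\qquad|\nabla^j\psi|\lesssim w_0|x|^{2-j}\quad(0\le j\le4),\label{wb}\\
\cB_\psi(f)\ge c_0\int w_0\Bigl(|\nabla f|^2+\frac{|f|^2}{|x|^2}\Bigr)\qquad\text{for all }f\in H^1.\label{wc}
\end{gather}
\end{lemma}

\begin{proof}
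Let $g(r):=2(\frac r{1+r})^k$, and let $\psi_0$ be the radial function with $\psi_0''=g$ and $\psi_0(0)=\psi_0'(0)=0$. As $g$ increases and $r^{-k}g$ decreases,
$$
\frac g{k+1}\le\frac{\psi_0'}r\le g.
$$
The eigenvalues of $\nabla^2\psi_0$ are $g$ and $\psi_0'/r$, so $\psi_0$ obeys \eqref{wb}.

By density, it suffices to prove \eqref{wc} for $f\in C_c^\infty(\R^d\setminus\{0\})$. On each ray, put $F:=g^{1/2}r^{(d-1)/2}f$. We have
$$
\Delta^2\psi_0=g''+\frac{2(d-1)}rg'+(d-1)(d-3)\Bigl(\frac g{r^2}-\frac{\psi_0'}{r^3}\Bigr),
$$
so an integration by parts gives
\begin{multline*}
\int_0^\infty\bigl(4g|\partial_rf|^2-\Delta^2\psi_0|f|^2\bigr)r^{d-1}dr\\
=\int_0^\infty\Bigl(4|F'|^2+\Bigl[(\log g)''+(d-1)(d-3)\frac{\psi_0'}{r^3g}\Bigr]|F|^2\Bigr)dr.
\end{multline*}
Here $(\log g)''\ge-k/r^2$, while $4\int|F'|^2\ge\int|F|^2/r^2$ by Hardy's inequality. The right-hand side is therefore at least
$$
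\Bigl(1-k+\frac{(d-1)(d-3)}{k+1}\Bigr)\int_0^\infty\frac{|F|^2}{r^2}\,dr=\frac{(d-2)^2-k^2}{k+1}\int_0^\infty\frac{|F|^2}{r^2}\,dr.
$$
The angular part of $\cB_{\psi_0}$ is nonnegative and $k<d-2$. Hence
$$
\cB_{\psi_0}(f)\gtrsim\int w_0\frac{|f|^2}{|x|^2}.
$$
By \eqref{wb}, $\int w_0|\nabla f|^2\lesssim\cB_{\psi_0}(f)+\int w_0|f|^2/|x|^2$. This proves \eqref{wc} for $\psi_0$.

Finally, $\phi_0:=r^2-\psi_0$ satisfies $\phi_0''=2-g$. Thus $0\le\phi_0\le r^2$, $\phi_0\ge r^2/2$ for $r\le1$, and $|\nabla^j\phi_0|\lesssim r^{1-j}\log r$ for $r\ge2$. Put $\phi:=\phi_0\,\beta(r/R_0)$. Then $\psi-\psi_0$ is supported in $r\ge R_0/2$, and
$$
|\nabla^j(\psi-\psi_0)|\lesssim R_0^{-1}(\log R_0)\,r^{2-j}.
$$
So \eqref{wb} and \eqref{wc} persist if $R_0$ is large.
\end{proof}

When a convex weight is flattened on a ball, the tangential eigenvalues of its Hessian vanish faster at the boundary than its Laplacian does. There, \eqref{gn} is not enough to absorb the nonlinear term. The following variant of \cite[Lemma 2.1]{liu} and \cite[Proposition 2.3]{zhang} takes its place.

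\begin{lemma}\label{edge}
There exists $\delta_0=\delta_0(d)>0$ with the following property. Let $v$ be an $H^1$ solution on a compact interval $I$, let $U:=\{\rho\le|x|\le8\rho\}$, and assume that $\int_U|v(t)|^2\le\delta_0$ for all $t\in I$. Then
$$
\int_I\int_{\rho\le|x|\le4\rho}\Bigl(\frac{|x|}\rho-1\Bigr)^9|v|^q\,dx\,dt\lesssim1+\frac{|I|}{\rho^2}+\frac1\rho\int_I\bigl\|\zeta(|x|/\rho)\nabla v(t)\bigr\|_{L^2(U)}dt.
$$
\end{lemma}

\begin{proof}
By scaling, we may take $\rho=1$. For $n\ge0$, let $U_n:=\{1+2^{-n}\le|x|\le8-2^{2-n}\}$. Choose cutoffs $0\le\beta_n\le1$, equal to one on $U_n$ and supported in $U_{n+1}$, with $|\nabla^j\beta_n|\lesssim2^{jn}$. Put
$$
X_n:=\int_I\int_{U_n}|v|^q,\qquad Y_n:=\int_I\|[\Delta,\beta_n]v\|_2\,dt.
$$
The $X_n$ are bounded in $n$. Since $\zeta\gtrsim2^{-5n}$ on $U_{n+1}$,
$$
Y_n\lesssim2^{6n}Y,\qquad\text{where}\quad Y:=|I|+\int_I\|\zeta\nabla v\|_{L^2(U)}dt.
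$$

Let $\eta_0=\eta_0(d)$ be small. Divide $I$ into at most $1+\eta_0^{-q}X_{n+1}+\delta_0^{-1/2}Y_n$ intervals $I'$ on which
$$
\|v\|_{L^q(I'\times U_{n+1})}\le\eta_0\qquad\text{and}\qquad\|[\Delta,\beta_n]v\|_{L^1_tL^2_x(I'\times\R^d)}\le\delta_0^{1/2}.
$$
We have $(i\partial_t+\Delta)(\beta_nv)=-|v|^{4/d}\beta_nv+[\Delta,\beta_n]v$. On each $I'$, \eqref{str} gives
$$
\|\beta_nv\|_{L^q_{t,x}}\lesssim\delta_0^{1/2}+\eta_0^{4/d}\|\beta_nv\|_{L^q_{t,x}},
$$
and the last term can be absorbed. Summing over the intervals,
$$
X_n\lesssim\delta_0^{q/2}\bigl(1+X_{n+1}+\delta_0^{-1/2}Y_n\bigr).
$$
Multiply by $2^{-9n}$ and sum in $n$. If $\delta_0$ is small, the terms $X_{n+1}$ are absorbed and we obtain $\sum2^{-9n}X_n\lesssim1+Y$. This proves the lemma.
\end{proof}

\section{Almost concavity of the localized variance}

In this section and the next, $S=\{a_1,\dots,a_J\}$ is any finite set, and $0<r_0\le1$ is such that the balls $B(a_j,10r_0)$ are disjoint. We consider $H^1$ solutions $v$ with
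$$
M(v)\le M_0\qquad\text{and}\qquad E(v)\le E_0.
$$
Three small constants $\delta\le\delta_0$, $\eps\le R_0^{-1}$, and $\kappa$, depending only on $d$ and $k$, will be fixed in the proof of Proposition~\ref{concave}. The constants $C$ and $c$ may depend on these and on $d,k,M_0,E_0,r_0,J$.

For $0<\lambda\le r_0^2$, we define
\begin{gather*}
V_\lambda(f):=\sum_j\int\eps^2\lambda\,\phi\Bigl(\frac{x-a_j}{\eps\sqrt\lambda}\Bigr)|f|^2dx,\\
W_\lambda(f):=\frac1\lambda\int_{|x|_S\le\sqrt\lambda}|x|_S^2|f|^2dx,\qquad n_\lambda(f):=\int_{|x|_S\le\sqrt\lambda}|f|^2dx.
\end{gather*}
By Lemma~\ref{weight},
\begin{equation}\label{VW}
\tfrac12\int_{|x|_S\le\eps\sqrt\lambda}|x|_S^2|f|^2dx\le V_\lambda(f)\le\lambda W_\lambda(f).
\end{equation}
We say that $v$ is \emph{$\rho$-confined} on $I$ if, for all $t\in I$,
\begin{equation}\label{conf}
\int_{\rho\le|x|_S\le4r_0}|v(t)|^2\le\delta\qquad\text{and}\qquad\sup_{|y|_S\ge2r_0}\int_{B(y,r_0/2)}|v(t)|^2\le\delta.
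\end{equation}
Nothing is assumed about $v$ in the region $|x|_S<\rho$.

Fix $\lambda\le r_0^2/36$ and put $L:=\eps\sqrt\lambda$. Let $\ell(t)$ be a $C^2$ function with
\begin{equation}\label{ell}
\lambda\le\ell\le36\lambda,\qquad|\ell'|\le4,\qquad|\ell''|\le2/\lambda.
\end{equation}
To propagate \eqref{conf}, we will add to the variance a multiple of one of the functions
\begin{equation}\label{chi}
\chi=0,\qquad\chi=\Bigl(1-\beta\bigl(\tfrac{|x|_S}L\bigr)\Bigr)\beta\bigl(\tfrac{|x|_S}{8r_0}\bigr),\qquad\chi=\beta\bigl(\tfrac{|x-y|}{r_0}\bigr)\ \text{ with }|y|_S\ge2r_0.
\end{equation}
Set
\begin{align*}
H(t)&:=V_{\ell(t)}(v(t))+\kappa L^2\int\chi|v(t)|^2\ \ge0,\\
D(t)&:=\int_{|x|_S\ge L/2}\Bigl(|\nabla v(t)|^2+\frac{|v(t)|^2}{|x|_S^2}\Bigr).
\end{align*}
Choose smooth functions with $\alpha_0^2+\dots+\alpha_J^2=1$ and $|\nabla\alpha_j|\lesssim r_0^{-1}$ such that, for $j\ge1$, $\alpha_j$ equals one on $B(a_j,r_0)$ and is supported in $B(a_j,2r_0)$. For a large constant $C_0$, put
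\begin{align*}
P(f)&:=r_0^{-2}\int_{r_0\le|x|_S\le2r_0}|f|^2,\\
\cR(f)&:=8\|\nabla(\alpha_0f)\|_2^2-\tfrac{8d}{d+2}\int_{|x|_S\ge r_0}|f|^q-C_0P(f).
\end{align*}

\begin{proposition}[Almost concavity]\label{concave}
Let $0<\rho\le L/8$. There is a $C^2$ function $G$ with $|G-H|\le C\rho^{k+2}\lambda^{-k/2}$ such that, whenever $v$ is $\rho$-confined on $[t_1,t_2]$,
\begin{equation}\label{main}
G'(t_2)-G'(t_1)+c\int_{t_1}^{t_2}D\,dt\le C(t_2-t_1)+C\cE,
\end{equation}
where $\cE:=\rho^{k-2}\lambda^{-k/2}(t_2-t_1+\rho^2)$. If $\chi=0$, then we also have
\begin{equation}\label{sharp}
G'(t_2)-G'(t_1)\le\int_{t_1}^{t_2}\bigl(16E(v)-\cR(v(t))\bigr)dt+C\cE.
\end{equation}
\end{proposition}

\begin{proof}
We treat $\chi=0$ first. Let
$$
L(t):=\eps\sqrt{\ell(t)}\in[L,6L],\qquad\psi^t(x):=L(t)^2\psi(x/L(t)).
$$
Note that $R_0L(t)\le r_0$. Let $\Phi_0(t,\cdot)$ be the compactly supported radial function with
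$$
\nabla\Phi_0=2x-\zeta(|x|/\rho)^2\,\nabla\psi^t.
$$
It equals $L(t)^2\phi(x/L(t))$ for $|x|\ge2\rho$, and by \eqref{wb} it differs from this function by $O(\rho^{k+2}L^{-k})$ elsewhere. Put
$$
\Phi(t,x):=\sum_j\Phi_0(t,x-a_j),\qquad\Psi:=|x|^2-\Phi,\qquad G(t):=\int\Phi|v|^2.
$$
The bound on $G-H$ follows. By \eqref{virial} and conservation of energy,
\begin{equation}\label{Gpp}
G''=16E(v)-\cB_\Psi(v)+\tfrac4{d+2}\int\Delta\Psi\,|v|^q+4\operatorname{Im}\int\bar v\,\nabla\Phi_t\cdot\nabla v+\int\Phi_{tt}|v|^2.
\end{equation}

We abbreviate
$$
z:=\zeta(|x|_S/\rho),\qquad w:=\min\{|x|_S/L(t),1\}^k,\qquad e_\rho:=\rho^{k-2}\lambda^{-k/2},
$$
and
$$
K:=\int wz^2\Bigl(|\nabla v|^2+\frac{|v|^2}{|x|_S^2}\Bigr).
$$
Let $K_{in}$ be the same integral with the additional factor $1-\alpha_0^2$.

\smallskip
\emph{The quadratic term.} For $|x|_S\ge r_0$ we have $\nabla^2\Psi=2\,\mathrm{Id}$. Hence
$$
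\cB_\Psi(v)=\sum_{j\ge1}\cB_\Psi(\alpha_jv)+8\|\nabla(\alpha_0v)\|_2^2-8\sum_{j\ge0}\int|\nabla\alpha_j|^2|v|^2.
$$
Fix $j\ge1$, translate $a_j$ to the origin, and put $f:=\alpha_jv$. Since $\zeta$ and $\psi^t$ are nondecreasing in $|x|$, we have $\nabla^2\Psi\ge z^2\nabla^2\psi^t$ on the support of $f$. Also,
$$
\int z^2\,\nabla^2\psi^t(\nabla f,\nabla\bar f)=\int\nabla^2\psi^t\bigl(\nabla(zf),\nabla(z\bar f)\bigr)+\int z\operatorname{div}(\nabla^2\psi^t\,\nabla z)|f|^2.
$$
On the support of $f$, the functions $z\operatorname{div}(\nabla^2\psi^t\nabla z)$, $\Delta^2\Psi-z^2\Delta^2\psi^t$, and $w|\nabla z|^2$ vanish outside $\rho\le|x|\le2\rho$, and they are bounded by $Ce_\rho$. Therefore
$$
\cB_\Psi(f)\ge\cB_{\psi^t}(zf)-Ce_\rho.
$$
We apply the rescaled form of \eqref{wc}, together with the inequality
$$
|\nabla(z\alpha_jv)|^2\ge\tfrac12z^2\alpha_j^2|\nabla v|^2-|\nabla(z\alpha_j)|^2|v|^2.
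$$
This gives
\begin{equation}\label{quad}
\cB_\Psi(v)\ge c_1K_{in}+8\|\nabla(\alpha_0v)\|_2^2-C_0P(v)-Ce_\rho,
\end{equation}
which fixes $C_0$.

\smallskip
\emph{The nonlinear term.} We have $\Delta\Psi=0$ for $|x|_S\le\rho$ and $\Delta\Psi=2d$ for $|x|_S\ge r_0$. In the region $4\rho\le|x|_S\le r_0$ we have $\Delta\Psi\lesssim w$. We cover this region by dyadic annuli contained in $\{2\rho\le|x|_S\le r_0\}$. On each of them $w$ is comparable to a constant, so \eqref{gn} and \eqref{conf} give
\begin{equation}\label{mid}
\int_{4\rho\le|x|_S\le r_0}w|v|^q\lesssim\delta^{2/d}K_{in}.
\end{equation}
In the region $\rho\le|x|_S\le4\rho$, we have $\Delta\Psi\lesssim(\rho/L)^k(|x|_S/\rho-1)^9$. Moreover,
$$
(\rho/L)^k\|z\nabla v\|_{L^2(\rho\le|x|_S\le8\rho)}^2\lesssim K_{in}.
$$
Applying Lemma~\ref{edge} at each $a_j$, and then Young's inequality, we get
$$
\tfrac4{d+2}\int_{t_1}^{t_2}\int_{|x|_S\le4\rho}\Delta\Psi\,|v|^q\le\tfrac{c_1}4\int_{t_1}^{t_2}K_{in}\,dt+C\cE.
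$$

\smallskip
\emph{The time derivatives of the weight.} These are supported in $|x|_S\le R_0L(t)$, where $|x|_S^2\lesssim\eps^2\lambda$. By \eqref{wb} and \eqref{ell},
$$
|\nabla\Phi_t|\lesssim\frac{wz^2|x|_S}\lambda\lesssim\eps^2\frac{wz^2}{|x|_S}.
$$
Similarly, $|\Phi_{tt}|\lesssim\eps^4w/|x|_S^2$ for $|x|_S\ge2\rho$, and $|\Phi_{tt}|\le Ce_\rho$ for $|x|_S\le2\rho$. So the last two terms in \eqref{Gpp} are at most $O(\eps^2)K_{in}+Ce_\rho$.

\smallskip
Choosing $\delta$ and $\eps$ small and integrating \eqref{Gpp}, we obtain
\begin{equation}\label{star}
G'(t_2)-G'(t_1)+\tfrac{c_1}4\int_{t_1}^{t_2}K_{in}\,dt\le\int_{t_1}^{t_2}\bigl(16E(v)-\cR(v)\bigr)dt+C\cE.
\end{equation}
This implies \eqref{sharp}.

Next, cover $\{|x|_S\ge r_0\}$ by the annuli $\{r_0\le|x-a_j|\le2r_0\}$ and by balls $B(y,r_0/2)$ with $|y|_S\ge2r_0$, with bounded overlap. By \eqref{gn} and \eqref{conf},
\begin{equation}\label{far}
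\int_{|x|_S\ge r_0}|v|^q\lesssim\delta^{2/d}K+C.
\end{equation}
After decreasing $\delta$, it follows that $\frac{c_1}4K_{in}+\cR(v)\ge c_2K-C$. As $K\gtrsim D$, \eqref{star} gives \eqref{main} for $\chi=0$, with $c_2K$ in place of $cD$.

For the other choices of $\chi$, we add $\kappa L^2\int\chi|v|^2$ to $G$. The function $\chi$ is supported in $|x|_S\ge L/2\ge4\rho$, where $w\gtrsim1$. It satisfies
$$
L^2|\nabla^2\chi|\lesssim1\qquad\text{and}\qquad L^2|\Delta^2\chi|\lesssim|x|_S^{-2}+r_0^{-2}.
$$
By \eqref{virial}, \eqref{mid}, and \eqref{far}, the second derivative of the added term is at most $O(\kappa)K+C$. This is absorbed by $c_2K$ if $\kappa$ is small.
\end{proof}

\section{Increment of the localized variance}

We now combine concavity with positivity. The hypotheses below are imposed at a single time; after that, we use only the fact that the solution continues to exist. Put $\delta_1:=\delta/32$.

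\begin{proposition}[Backward increment]\label{step}
There exist $\eta,\lambda_*>0$, depending only on $d,k,M_0,E_0,r_0,J$, with the following property. Let $0<\lambda\le\lambda_*$ and $h\in\{\lambda,7\lambda\}$. Let $v$ be a solution on $[t_0-2h,t_0+h)$ such that
\begin{equation}\label{hyp}
\begin{gathered}
W_\lambda(v(t_0))\le\eta,\qquad\int_{\sqrt\lambda\le|x|_S\le8r_0}|v(t_0)|^2\le\delta_1,\\
\sup_{|y|_S\ge2r_0}\int_{B(y,r_0)}|v(t_0)|^2\le\delta_1.
\end{gathered}
\end{equation}
Put $b:=\lambda^{-1}V_\lambda(v(t_0))$. Then
\begin{equation}\label{A}
V_{\lambda+h}(v(t_0-h))\le2V_\lambda(v(t_0))+C\lambda\bigl(\lambda+b^{1+\frac1\theta}\bigr).
\end{equation}
For all $t\in[t_0-h,t_0]$ and $\mu\in[\lambda,8\lambda]$,
\begin{equation}\label{B}
W_\mu(v(t))+\bigl|n_\mu(v(t))-n_\lambda(v(t_0))\bigr|\le C(b+\lambda).
\end{equation}
Moreover,
\begin{equation}\label{C}
\int_{t_0-h}^{t_0}\int_{|x|_S\ge\sqrt\lambda}|\nabla v|^2\,dx\,dt\le C(b+\lambda).
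\end{equation}
Finally, $v$ is $\rho$-confined on $[t_0-2h,t_0+h)$ for some $\rho\le\eps\sqrt\lambda/8$ with $\rho^2\le C\lambda(b+\lambda)$.
\end{proposition}

\begin{proof}
Take $\ell(t):=\lambda+(t-t_0)^2/h$, which satisfies \eqref{ell} on $[t_0-2h,t_0+h)$. Put
$$
\bar b:=b+\lambda,\qquad\rho^2:=A\lambda\bar b,\qquad e:=\lambda+(A\bar b)^{1+\frac1\theta},
$$
where $A$ is a large constant to be chosen. By \eqref{VW}, $\bar b\le\eta+\lambda_*$. We will choose $\eta$ and $\lambda_*$ after $A$, so small that
$$
\rho\le L/8,\qquad e\le2\bar b,\qquad4\eta/\eps^2\le\delta_1.
$$
The last condition and \eqref{hyp} give $\int\chi|v(t_0)|^2\le2\delta_1$ for each $\chi$ in \eqref{chi}. Until $A$ is fixed, the constants $C$ do not depend on it.

For $0\le s<h$, let $I_s:=[t_0-2s,t_0+s]$, and suppose that $v$ is $\rho$-confined on $I_s$. Since $|I_s|\le21\lambda$ and $\frac k2-1=1+\frac1\theta$, Proposition~\ref{concave} gives $|G-H|\le C\lambda e$ and
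\begin{equation}\label{slope}
G'(t_2)-G'(t_1)+c\int_{t_1}^{t_2}D\,dt\le Ce\qquad\text{for }t_1\le t_2\text{ in }I_s.
\end{equation}
Let $0<s'\le s$. We average \eqref{slope} over $t_2\in[t_0,t_0+s']$ and over $t_1$ in $[t_0-s',t_0]$ or $[t_0-2s',t_0]$. This yields
\begin{align}
H(t_0-s')+H(t_0+s')&\le2H(t_0)+C\lambda e,\label{two}\\
H(t_0-2s')+2H(t_0+s')&\le3H(t_0)+C\lambda e.\label{three}
\end{align}
As $H\ge0$, \eqref{three} implies that $H\le3H(t_0)+C\lambda\bar b$ on all of $I_s$. Taking $\chi=0$, and then the other choices of $\chi$, we find
\begin{equation}\label{harnack}
V_{\ell(t)}(v(t))\le C\lambda\bar b\qquad\text{and}\qquad\int\chi|v(t)|^2\le6\delta_1+C\bar b\qquad\text{on }I_s.
\end{equation}

By \eqref{VW}, the first bound gives $\int_{\rho\le|x|_S\le L}|v(t)|^2\le C/A$. We fix $A$ so that this is at most $\delta/4$. We then take $\eta$ and $\lambda_*$ so small that the second bound in \eqref{harnack} is at most $\delta/4$ as well. Thus \eqref{conf} holds on $I_s$ with $\delta/2$ in place of $\delta$.

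At $t=t_0$, the bounds \eqref{harnack} follow directly from \eqref{hyp}. Since $v$ is continuous in $L^2$, a continuity argument in $s$ shows that $v$ is $\rho$-confined on every $I_s$ with $s<h$. In particular, \eqref{slope} through \eqref{harnack} hold for all $s<h$.

From now on we take $\chi=0$. To obtain \eqref{A}, we drop the nonnegative term $H(t_0+s')$ from \eqref{two} and let $s'\nearrow h$. Here we use $\ell(t_0-h)=\lambda+h$ and $e\le C(\lambda+b^{1+1/\theta})$.

Next, average \eqref{slope} over $t_1\in[t_0-\frac32h,t_0-h]$ and $t_2\in[t_0,t_0+\frac12h]$. As $|G|\le C\lambda\bar b$, we get
\begin{equation}\label{Dint}
\int_{t_0-h}^{t_0}D\,dt\le C\bar b.
\end{equation}
This contains \eqref{C}.

It remains to prove \eqref{B}. Consider the cutoffs
$$
\chi_1:=\beta(|x|_S/L)\qquad\text{and}\qquad\chi_2:=(1-\chi_1)\,\beta\bigl(|x|_S/(6\sqrt\lambda)\bigr).
$$
Their gradients are supported in $|x|_S\ge L/2$ and bounded by $C/|x|_S$. Hence
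$$
\Bigl|\frac d{dt}\int\chi_i|v|^2\Bigr|=\Bigl|2\operatorname{Im}\int\bar v\,\nabla\chi_i\cdot\nabla v\Bigr|\le CD.
$$
By \eqref{Dint}, both $\int\chi_1|v|^2$ and $\int\chi_2|v|^2$ oscillate by at most $C\bar b$ on $[t_0-h,t_0]$. In addition, $\int\chi_2|v|^2\le C\lambda D$, so the time average of $\int\chi_2|v|^2$ is at most $C\bar b$. Together with \eqref{harnack} and \eqref{VW}, this gives
$$
\int_{L/2\le|x|_S\le3\sqrt\lambda}|v(t)|^2+\frac1\lambda\int_{|x|_S\le L}|x|_S^2|v(t)|^2\le C\bar b\qquad\text{for }t\in[t_0-h,t_0].
$$
Consequently, $W_\mu(v(t))\le C\bar b$, and $n_\mu(v(t))$ differs from $\int\chi_1|v(t)|^2$ by at most $C\bar b$. This proves \eqref{B}.
\end{proof}

\section{Proof of Theorem~\ref{gap}}\label{secgap}

We begin with some preparations that are also used in the next two sections. Let $u$ blow up at time $T$, and let $S$, $m$, and $u^*$ be given by Theorem~\ref{Z}. Take $M_0:=M(u_0)+1$ and any $E_0\ge E(u_0)$.

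Recall that $\delta_1$ depends only on $d$ and $k$. By Theorem~\ref{Z}, for every sufficiently small $r_0$ there exists $t_*\in(0,T)$ such that
$$
\int_{|x|_S\le8r_0}|u(t)|^2\le m+\frac{\delta_1}4\qquad\text{and}\qquad\sup_{|y|_S\ge2r_0}\int_{B(y,r_0)}|u(t)|^2\le\frac{\delta_1}2
$$
for $t_*\le t<T$. Fix such an $r_0$. Define
$$
b(t,\lambda):=\lambda^{-1}V_\lambda(u(t)),\qquad\Omega(t,\lambda):=W_\lambda(u(t))+\bigl(m-n_\lambda(u(t))\bigr)_+.
$$
Then $b\le\Omega$ and $\omega(t)=\Omega(t,T-t)$.

Let $0<\eta_1\le\frac12\min\{\eta,\delta_1\}$. We call a pair $(t,\lambda)$ \emph{good} if
$$
t_*\le t<T,\qquad\lambda\le\min\{\lambda_*,t_*/14\},\qquad\Omega(t,\lambda)\le\eta_1.
$$
At a good pair, $u(t)$ satisfies \eqref{hyp} with strict inequalities.

We will iterate Proposition~\ref{step} along sequences of the form
$$
t_{i+1}=t_i-h_i,\qquad\lambda_{i+1}=\lambda_i+h_i,\qquad b_i:=b(t_i,\lambda_i).
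$$
Suppose that $u$ satisfies \eqref{B} at the steps $0,\dots,i$. Adding the increments of the inner mass, we obtain
\begin{equation}\label{sum}
\Omega(t,\mu)\le\Omega(t_0,\lambda_0)+C\sum_{j\le i}(b_j+\lambda_j)
\end{equation}
for $t\in[t_{i+1},t_i]$ and $\mu\in[\lambda_i,\lambda_{i+1}]$.

We turn to the theorem. Clearly (I) and (II) exclude each other. Assume that (II) fails. Then there is a sequence $\tau_n\to0$ such that $\omega_n:=\omega(T-\tau_n)$ satisfies $\omega_n|\log\tau_n|^\theta\to0$. Let $\bar\tau$ be small and independent of $n$, and put
$$
\lambda_i=h_i:=2^i\tau_n,\qquad t_i:=T-\lambda_i.
$$
The number $N_n$ of indices with $\lambda_i\le\bar\tau$ is $O(|\log\tau_n|)$. As $\theta>1$,
\begin{equation}\label{Nn}
N_n\omega_n^{1/\theta}\to0\qquad\text{and}\qquad N_n\omega_n\to0.
\end{equation}

The solution $u$ exists up to time $t_i+h_i=T$. So Proposition~\ref{step} applies whenever $(t_i,\lambda_i)$ is good, and \eqref{A} gives
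\begin{equation}\label{rec}
b_{i+1}\le b_i+C_1\bigl(\lambda_i+b_i^{1+\frac1\theta}\bigr).
\end{equation}
We claim that, for large $n$ and all $i$ with $\lambda_i\le\bar\tau$, the pair $(t_i,\lambda_i)$ is good and
$$
b_i\le2\omega_n+2C_1\lambda_i.
$$
This is true for $i=0$. If it holds up to the index $i$, then summing \eqref{rec} yields
$$
b_{i+1}\le\omega_n+C_1\lambda_{i+1}+CN_n\omega_n^{1+\frac1\theta}+C\lambda_{i+1}^{1+\frac1\theta}\le2\omega_n+2C_1\lambda_{i+1},
$$
provided $\bar\tau$ is small and $n$ is large; here we used \eqref{Nn}. Furthermore, \eqref{sum} gives
\begin{equation}\label{omb}
\omega(t)\le CN_n\omega_n+C(T-t)\qquad\text{for }t\in[t_{i+1},t_i].
\end{equation}
In particular, $(t_{i+1},\lambda_{i+1})$ is good, again for small $\bar\tau$ and large $n$. This proves the claim.

It follows that \eqref{omb} holds whenever $\tau_n\le T-t\le\bar\tau$. Fixing $t$ and letting $n\to\infty$, we conclude that $\omega(t)\le C(T-t)$. This is (I). \qed

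\section{Proof of Theorem~\ref{stable}}

By Lemma~\ref{cont}, solutions whose data are close to $u_0$ in $L^2$ cannot blow up much earlier than $T$. So if the theorem fails, there exist $\sigma>0$, $E_0\ge E(u_0)$, and $H^1$ solutions $v_n$ on $[0,T+\sigma)$ with
$$
v_n(0)\to u_0\ \text{ in }L^2\qquad\text{and}\qquad E(v_n)\le E_0.
$$
We will show that $u$ is then of conformal type. We keep the notation of Section~\ref{secgap}.

Let $(t,\lambda)$ be a good pair with $7\lambda\le\sigma$. By Lemma~\ref{cont}, $v_n(t)$ satisfies \eqref{hyp} for large $n$. Since $v_n$ exists on $[t-14\lambda,t+7\lambda)$, Proposition~\ref{step} applies to $v_n$ with $h=7\lambda$.

The conclusions \eqref{A} and \eqref{B} involve only times in $[t-7\lambda,t]$, and they are preserved under $L^2$ limits. Hence they hold for $u$ as well, even if $t+7\lambda>T$. In particular,
\begin{equation}\label{contract}
b(t-7\lambda,8\lambda)\le\tfrac14b(t,\lambda)+C\bigl(\lambda+b(t,\lambda)^{1+\frac1\theta}\bigr)\le\tfrac12b(t,\lambda)+C\lambda,
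\end{equation}
provided $\eta_1$ is chosen small enough.

Fix a small $\tau>0$. Let $N$ be large and put $\lambda_0:=8^{-N}\tau$. By Theorem~\ref{Z},
$$
\limsup_{t\nearrow T}\Omega(t,\lambda_0)\le\int_{|x|_S\le\sqrt{\lambda_0}}|u^*|^2.
$$
The right-hand side tends to zero as $N\to\infty$. So we may choose $t_0\in(T-\lambda_0,T)$, depending on $N$, in such a way that
$$
\Omega_N:=\Omega(t_0,\lambda_0)\to0\qquad\text{as }N\to\infty.
$$
Put
$$
\lambda_i:=8^i\lambda_0,\qquad h_i:=7\lambda_i,\qquad t_i:=t_0+\lambda_0-\lambda_i\qquad(0\le i\le N).
$$
As long as the preceding pairs are good, \eqref{contract} and \eqref{sum} give
$$
b_i\le2^{-i}\Omega_N+C\lambda_i\qquad\text{and}\qquad\Omega(t_i,\lambda_i)\le C(\Omega_N+\lambda_i).
$$
If $\tau$ is small and $N$ is large, the second bound shows that $(t_i,\lambda_i)$ is good too. By induction, both bounds hold up to $i=N$; thus
$$
\Omega(t_N,\tau)\le C(\Omega_N+\tau).
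$$
As $N\to\infty$, we have $t_N\to T-\tau$. Therefore $\omega(T-\tau)\le C\tau$ for all small $\tau$. This contradicts the assumption that $u$ is of parabolic type. \qed

\section{Proof of Theorem~\ref{conformal}}

Assume that $\omega(T-\tau)\le C\tau$ for small $\tau$. By \eqref{omega} and Chebyshev's inequality,
$$
\int_{|x|_S\le K\tau}|u(T-\tau)|^2\ge m-C\tau-CK^{-2}.
$$
For a large fixed $K$ and small $\tau$, this is at least $m/2$. By H\"older's inequality and Sobolev embedding, the left-hand side is at most $C_s(K\tau)^{2s}\|u(T-\tau)\|_{\dot H^s}^2$. This proves \eqref{conc}.

For small $\tau$, the pair $(T-\tau,\tau)$ is good and $b(\tau):=b(T-\tau,\tau)\le C\tau$. Applying \eqref{C} with $\lambda=h=\tau$, we get
\begin{equation}\label{ext}
\int_{T-2\tau}^{T-\tau}\int_{|x|_S\ge\sqrt\tau}|\nabla u|^2\,dx\,dt\le C\tau.
\end{equation}
So there exist $t_n\nearrow T$ and $r_n\to0$ with $\int_{|x|_S\ge r_n}|\nabla u(t_n)|^2\le C$. By Theorem~\ref{Z} and weak lower semicontinuity, $\nabla u^*\in L^2(\R^d\setminus S)$. Finite sets are removable for $H^1$, and hence $u^*\in H^1(\R^d)$.

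It remains to compare the energies. Let $t_0:=T-\tau$, and introduce the average
$$
\langle f\rangle_\tau:=\tau^{-2}\int_{T-2\tau}^T(\tau-|t-t_0|)f(t)\,dt.
$$
Summing \eqref{ext} over dyadic scales gives
\begin{equation}\label{ext2}
\int_{T-2\tau}^T\|u(t)\|_{H^1(|x|_S>r_0)}^2dt\le C\tau.
\end{equation}
By the covering used for \eqref{far},
$$
\int_{|x|_S>r_0}|f|^q\le C\|f\|_{L^2(|x|_S>r_0)}^{4/d}\|f\|_{H^1(|x|_S>r_0)}^2.
$$
In particular, $\cR(u(t))$ is integrable up to time $T$. Taking $f=u(t)-u^*$ and using \eqref{ext2} and Theorem~\ref{Z}, we also find
$$
\Bigl\langle\int_{|x|_S>r_0}|u-u^*|^q\Bigr\rangle_\tau\to0\qquad\text{as }\tau\to0.
$$
Moreover, $\langle\alpha_0u\rangle_\tau\to\alpha_0u^*$ in $L^2$. So Jensen's inequality and lower semicontinuity give
$$
\liminf_{\tau\to0}\bigl\langle\|\nabla(\alpha_0u)\|_2^2\bigr\rangle_\tau\ge\|\nabla(\alpha_0u^*)\|_2^2.
$$
Altogether,
\begin{equation}\label{lsc}
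\liminf_{\tau\to0}\langle\cR(u)\rangle_\tau\ge\cR(u^*).
\end{equation}

By Proposition~\ref{step}, $u$ is $\rho$-confined on $[T-2\tau,T)$ with $\rho\le C\tau$. We apply \eqref{sharp} with
$$
\lambda=\tau,\qquad\ell(t)=\tau+(t-t_0)^2/\tau,\qquad t_1=t_0-s,\qquad t_2=t_0+s.
$$
Since $k>4$, we have $\cE=o(\tau)$ and $G-H=o(\tau^2)$. We integrate over $0<s<s_1$, drop the term $H(t_0+s_1)\ge0$, and let $s_1\nearrow\tau$. Using \eqref{lsc}, we obtain
$$
2\tau\bigl(b(2\tau)-b(\tau)\bigr)\le\tau^2\bigl(16E(u_0)-\cR(u^*)+o(1)\bigr).
$$
If $\cR(u^*)>16E(u_0)$, then $b(2\tau)<b(\tau)$ for all small $\tau$. This is impossible, because $b\ge0$ and $b(\tau)\to0$ as $\tau\to0$. Thus $\cR(u^*)\le16E(u_0)$.

This holds for all small $r_0$, and the constant $C_0$ in $\cR$ does not depend on $r_0$. As $r_0\to0$, Hardy's inequality gives $P(u^*)\to0$ and $\alpha_0u^*\to u^*$ in $H^1$. Hence $\cR(u^*)\to16E(u^*)$, and we conclude that $E(u^*)\le E(u_0)$. \qed

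\begin{proof}[Proof of Corollary~\ref{cor2}]
By Theorem~\ref{conformal}, each $u^{(j)}$ is an $H^1$ solution of negative energy. Hence it blows up in finite time, by \cite[Theorem 1.1]{liu}, and $M(u^{(j)})>M(Q)$. By Theorem~\ref{Z}, $M(u^{(j)})\le M(u_0)-jM(Q)$. So the process stops at some $j<M(u_0)/M(Q)-1$. By Theorem~\ref{gap}, the last singularity is of parabolic type.
\end{proof}

\end{document}
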